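\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}

\begin{document}

\title{Geometric invariance of Bieri--Strebel cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bieri--Strebel invariant is preserved by quasi-isometry, and even by integrable measure equivalence, among all finitely generated metabelian groups with torsion commutator subgroup.
\end{abstract}
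\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated metabelian group with commutator subgroup $A$ and abelianization $Q$. The \emph{Bieri--Strebel cone} $\Trop(\Gamma)\subset\Hom(\Gamma,\RR)$ consists of zero and the characters $\chi$ for which $A$ is not finitely generated over the monoid ring of $\{q\in Q:\chi(q)\geq0\}$. Up to sign, it is the cone over the complement of the invariant $\Sigma^1(\Gamma)$ of \cite{BNS}. It is a rational polyhedral fan \cite{BG}, and $\Gamma$ is finitely presented exactly when it contains no line \cite{BS}. If $A$ is a torsion group, then $\Trop(\Gamma)$ is the tropicalization of the support of the module $A$, and the tropicalization of every subvariety of a torus over a finite field arises in this way.

A \emph{coupling} of two groups $\Gamma$ and $\Gamma'$ is a standard measure space $\Omega$ with commuting measure preserving actions, of $\Gamma$ on the right and of $\Gamma'$ on the left, together with fundamental domains $X$ for $\Gamma'$ and $X'$ for $\Gamma$ of finite positive measure. For $x\in X$ and $\gamma\in\Gamma$, let $\varphi(x,\gamma)\in\Gamma'$ be the element such that $x\gamma\in\varphi(x,\gamma)X$. The coupling is \emph{integrable} if the word length of $\varphi(\cdot,\gamma)$ is integrable for every $\gamma$, and likewise with the two groups exchanged. Groups that admit such a coupling are \emph{integrably measure equivalent} \cite{BFS}. Quasi-isometric amenable groups are integrably measure equivalent \cite[Section~2]{Shalom}.

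\begin{thm}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be finitely generated metabelian groups with torsion commutator subgroups. Suppose that they are quasi-isometric or, more generally, integrably measure equivalent. Then there is a linear isomorphism from the span of $\Trop(\Gamma')$ to the span of $\Trop(\Gamma)$ that takes $\Trop(\Gamma')$ onto $\Trop(\Gamma)$.
\end{thm}

\noindent The groups need not be finitely presented or split over their commutator subgroups, and the supports may be reducible, nonreduced, and of mixed dimension. In the quasi-isometric case the isomorphism extends to the full character spaces, because quasi-isometric solvable groups have the same Hirsch length \cite{Sauer}. In the measurable case, the theorem implies that finite presentability is preserved within this class of groups.

Farb and Mosher asked in 2000 for a quasi-isometry classification of metabelian groups \cite[Sections~1 and~6]{FMsurvey}, having treated the finitely presented, nonpolycyclic, abelian-by-cyclic ones \cite{FM}. A basic question within that problem is whether the large scale geometry determines the Bieri--Strebel cone. Theorem~\ref{thm:main} settles this question for groups with torsion commutator subgroup. It does not give a full classification, and the question for other metabelian groups remains open. The closest earlier results describe the quasi-isometries of lamplighter groups over $\ZZ$ \cite{EFW}, of their higher rank analogues \cite{DPT}, and of lamplighter groups over $\ZZ^n$ \cite{GT}. In each of these cases the cone is a linear space or a finite union of rays. Polycyclic groups, for which the cone is zero, were recently shown to form a quasi-isometrically rigid class \cite{OpenAI}. Known invariants of integrable measure equivalence include growth \cite[Appendix by Bowen]{Austin} and the isoperimetric profile \cite{DKLMT}.

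Example~\ref{ex:newton} illustrates how much information the theorem recovers, and Example~\ref{ex:sharp} shows that its measurable form needs both the torsion hypothesis and the first moment.

\begin{ex}\label{ex:newton}
Let $f\in\FF_p[\ZZ^n]$ have an $n$-dimensional Newton polytope, and put
\[
\Gamma_f=\bigl(\FF_p[\ZZ^n]/(f)\bigr)\rtimes\ZZ^n.
\]
The cone of $\Gamma_f$ is the union of the walls of the normal fan of this polytope. Hence the quasi-isometry type of $\Gamma_f$ determines the normal fan up to a linear isomorphism, and in particular the combinatorial type of the polytope. For $f=1+t_1+t_2$ one obtains the reduction modulo $p$ of Baumslag's finitely presented group, whose cone has three rays. It is therefore not integrably measure equivalent to $\FF_p\wr\ZZ$ or to $(\FF_p\wr\ZZ)^2$, whose cones have two and four rays.
\end{ex}

\begin{ex}\label{ex:sharp}
The Baumslag--Solitar group $\ZZ[1/2]\rtimes\ZZ$ is integrably measure equivalent to $\FF_2\wr\ZZ$ \cite{DKLMT}. The first cone is a ray and the second is a line. It is also shown in \cite{DKLMT} that $\FF_2\wr\ZZ^n$ and $\FF_2\wr\ZZ^{n+1}$ admit a coupling with finite moments of all orders less than $n/(n+1)$. Their cones are $\RR^n$ and $\RR^{n+1}$, so no moment condition of order less than 1 suffices.
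\end{ex}

\section{Proof of invariance}

The linear map is obtained by averaging the cocycle $\varphi$, as in the work of Shalom \cite{Shalom} and Austin \cite{Austin}. The main difficulty is to show that it is injective on the span of the cone. We prove this by descending induction on the dimensions of the associated primes, comparing the number of elements in a long thin box of $\Gamma$ with the room available for its image in $\Gamma'$. The lower bound adapts the hypercube argument of Erschler \cite{Erschler}, applied to wreath product subgroups as in \cite{Jacoboni}. Components of higher dimension in $\Gamma'$ would provide too much room. We remove their contribution by using valuations in general position, together with sparse Frobenius relations of the kind found by Ledrappier \cite{Ledrappier}.

Passing to subgroups of finite index preserves integrable measure equivalence \cite[Appendix~A]{BFS}. Replacing $Q$ by a complement of its torsion subgroup does not change the cone. We may therefore assume that there is an exact sequence
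\[
1\longrightarrow A\longrightarrow\Gamma\overset{\pi}{\longrightarrow}Q\longrightarrow1,
\]
with $Q$ free abelian and $A$ a finitely generated $\ZZ[Q]$-module of finite exponent, and similarly for $\Gamma'$. We write $Q$ and $A$ additively, and put $t^qa=\gamma a\gamma^{-1}$ when $\pi(\gamma)=q$. All modules below, apart from completions, are finitely generated and have finite exponent.

Define $\Trop(M)\subset\Hom(Q,\RR)$ for a $\ZZ[Q]$-module $M$ just as for $A$. For a prime $\pp$, write $\Trop(\pp)$ and $\dim\pp$ for the cone and the Krull dimension of $\ZZ[Q]/\pp$. We use two standard facts.
\begin{enumerate}
\item[(T1)] If $\chi\notin\Trop(M)$, then some element of $\ZZ[Q]$ supported in $\{\chi>0\}$ acts on $M$ as the identity \cite[Proposition~2.1]{BS}.
\item[(T2)] If $M\neq0$, then $\Trop(M)$ is the union of the cones $\Trop(\pp)$ for $\pp\in\Ass M$. The cone $\Trop(\pp)$ consists of the characters induced by real valuations on the fraction field of $\ZZ[Q]/\pp$. It is the support of a rational fan of pure dimension $\dim\pp$ that is balanced for some positive weights. See \cite[Section~2]{BS}, \cite{BG}, and \cite[Theorem~3.3.5]{MS}.
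\end{enumerate}

The following lemma reduces the theorem to finding linear isomorphisms in both directions that take each cone into the other.

\begin{lem}\label{lem:onto}
Let $T=\Trop(M)$. If $\alpha$ is a linear automorphism of the span of $T$ and $\alpha T\subset T$, then $\alpha T=T$.
\end{lem}

\begin{proof}
For $d\geq1$, let $T_d$ be the union of $\{0\}$ and the cones $\Trop(\pp)$ with $\pp\in\Ass M$ and $\dim\pp\geq d$. Its nonzero points are those at which $T$ has local dimension at least $d$, so $\alpha T_d\subset T_d$. We prove equality by descending induction.

Suppose that $\alpha T_{d+1}=T_{d+1}$. Then $\alpha$ maps $Z=T_d\setminus T_{d+1}$ into itself. It therefore permutes the finitely many $d$-dimensional subspaces that meet $Z$ in dimension $d$, and these subspaces cover $Z$. Let $W$ be the set of points outside $T_{d+1}$ that lie in exactly one of them. Then $\alpha$ permutes the finitely many connected components of $W$. The subset $Z\cap W$ is closed in $W$. It is also open, because a balanced $d$-dimensional fan that is contained in a $d$-dimensional subspace near one of its points must fill a neighborhood of that point in the subspace. So $Z\cap W$ is a union of components that is mapped into itself, and hence onto itself. Since it is dense in $Z$, we have $\alpha T_d=T_d$.
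\end{proof}

Given a finite generating set $S$ of $M$ and a nonzero rational character $\chi$, put
\[
v_\chi(m)=\sup\bigl\{r: m\text{ is in the $\ZZ$-span of the $t^qs$ with $s\in S$ and $\chi(q)\geq r$}\bigr\}.
\]
This function takes values in $\RR\cup\{\infty\}$, and satisfies
\[
v_\chi(m\pm m')\geq\min\{v_\chi(m),v_\chi(m')\}\quad\text{and}\quad v_\chi(t^qm)=\chi(q)+v_\chi(m).
\]
A homomorphism of modules decreases $v_\chi$ by at most a constant. An inclusion $M_0\subset M$ also increases it by at most a constant. Indeed, the monoid ring of $\{\chi\geq0\}$ is noetherian, so the intersection of $M_0$ with $\{m\in M:v_\chi(m)\geq0\}$ is finitely generated over it. The function $v_\chi$ of $M_0$ is then bounded below on this intersection, and the claim follows after multiplying by monomials.

We will count elements of a module by means of finitely many characters, which can be chosen to avoid any given subspaces of smaller dimension.

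\begin{lem}\label{lem:count}
For each $\pp\in\Ass M$, let $Y_\pp\subset\Hom(Q,\RR)$ be contained in a finite, possibly empty, union of subspaces of dimension less than $\dim\pp$. There are finite sets $C_\pp\subset\Trop(\pp)\setminus Y_\pp$ of nonzero rational characters and a constant $c$ such that, for any numbers $r_\pp\geq0$, the subgroup
\[
E=\{m\in M: v_\chi(m)\geq-r_\pp\text{ for all $\pp\in\Ass M$ and $\chi\in C_\pp$}\}
\]
satisfies $\log|E|\leq c\sum_\pp(1+r_\pp)^{\dim\pp}$.
\end{lem}

\begin{proof}
First let $M=\ZZ[Q]/\pp$, with generator 1, characteristic $p$, and dimension $e$. If $e=0$, then $M$ is finite and we take $C_\pp$ to be empty. Otherwise, Noether normalization for Laurent polynomial rings gives a subgroup $Q_0\subset Q$ of rank $e$ such that $M$ is a finite extension of $\FF_p[Q_0]$. Choose a finite set $\Theta$ of nonzero rational characters that positively spans $\Hom(Q_0,\RR)$ and avoids the image of $Y_\pp$. Each $\theta\in\Theta$ defines a monomial valuation on $\FF_p(Q_0)$, which has finitely many extensions $w$ to the fraction field of $M$. Let $C_\pp$ be the set of characters $\chi_w(q)=w(t^q)$ so obtained. They are rational, and they lie in $\Trop(\pp)\setminus Y_\pp$.

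For $m\in E$ we have $w(m)\geq v_{\chi_w}(m)\geq-r_\pp$ for all of these $w$. Let $D$ be the degree of the field extension. The coefficients of the characteristic polynomial of $m$ lie in $\FF_p[Q_0]$, and are supported in the polytope on which $\theta\geq-Dr_\pp$ for all $\theta\in\Theta$. This polytope has $O((1+r_\pp)^e)$ lattice points. Since each characteristic polynomial has at most $D$ roots, the bound follows.

In general, $M$ has a finite filtration $(M_i)$ whose quotients embed in the rings $\ZZ[Q]/\pp$ with $\pp\in\Ass M$. To see this, embed $M$ in a sum of coprimary modules, and filter a $\pp$-coprimary summand by the annihilators of the powers of $\pp$. The successive quotients are torsion free over $\ZZ[Q]/\pp$, so they embed in free modules. Now $|E|$ is the product of the orders of the images of $E\cap M_i$ in $M_i/M_{i-1}$. By the comparison of the functions $v_\chi$ above, the first case applies to each image, with $r_\pp$ increased by a constant.
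\end{proof}

We now fix an integrable coupling. By ergodic decomposition, we may assume that $\Gamma\times\Gamma'$ acts ergodically. Normalize the measure on $X$ to be a probability measure. The formula $x\cdot\gamma=\varphi(x,\gamma)^{-1}x\gamma$ defines an ergodic measure preserving action of $\Gamma$ on $X$, and $\varphi(x,\gamma\delta)=\varphi(x,\gamma)\varphi(x\cdot\gamma,\delta)$.

To put coordinates on $\Gamma'$, choose $g_0\in\Gamma'$ such that $1-t^{\pi'(g_0)}$ lies in no positive dimensional associated prime of $A'$. This is possible because each such prime excludes only a subgroup of infinite index in $Q'$. The commutator $\beta(\gamma')=\gamma'g_0\gamma'^{-1}g_0^{-1}$ is a crossed homomorphism from $\Gamma'$ to $A'$, so it defines an affine action
\[
\gamma'*z=\beta(\gamma')+t^{\pi'(\gamma')}z
\]
on $A'$. The restriction of $\beta$ to $A'$ is multiplication by $1-t^{\pi'(g_0)}$, which has finite kernel. Hence the fibers of $(\beta,\pi')$ have bounded size. Put $h=\pi'\circ\varphi$ and $b=\beta\circ\varphi$. Then
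\begin{equation}\label{eq:cocycle}
\begin{split}
h(x,\gamma\delta)&=h(x,\gamma)+h(x\cdot\gamma,\delta),\\
b(x,\gamma\delta)&=b(x,\gamma)+t^{h(x,\gamma)}b(x\cdot\gamma,\delta).
\end{split}
\end{equation}
The mean of $h(\cdot,\gamma)$ is additive in $\gamma$, so it vanishes on $A$. It therefore equals $\lambda\pi(\gamma)$ for a linear map $\lambda\colon Q\otimes\RR\to Q'\otimes\RR$. The isomorphism in Theorem~\ref{thm:main} will be a restriction of the dual map $\lambda^*$.

\begin{lem}\label{lem:drift}
For every $g\in\Gamma$, we have $h(x,g^k)/k\to\lambda\pi(g)$ for almost every $x$.
\end{lem}

\begin{proof}
By the ergodic theorem, $h(\cdot,g^k)/k$ converges almost everywhere and in $L^1$ to a $g$-invariant function $\ell_g$ with mean $\lambda\pi(g)$. We must show that $\ell_g$ is constant.

We first show that it is invariant under each $s\in A$. Write $U_\gamma f(x)=f(x\cdot\gamma)$ and $s_k=g^ksg^{-k}$. Applying \eqref{eq:cocycle} to $s_kg^k=g^ks$ shows that
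\[
\tfrac1k h(\cdot,s_k)-(1-U_{s_k})\ell_g\longrightarrow0\quad\text{in }L^1.
\]
Since $s$ and $s_k$ commute, $(1-U_s)h(\cdot,s_k)=(1-U_{s_k})h(\cdot,s)$, which is bounded in $L^1$. Hence $(1-U_s)(1-U_{s_k})\ell_g\to0$. Let $J$ be the operator that averages over the finite group generated by $s$, and let $P$ be conditional expectation onto the $g$-invariant functions. The operator $1-J$ is a multiple of $1-U_s$ by a polynomial in $U_s$, so
\[
(1-J)U_g^k(1-J)\ell_g\longrightarrow0.
\]
Averaging over $k$ and applying $P$ gives $(1-PJ)^2\ell_g=0$. Thus $(PJ)^k\ell_g=\ell_g-k(1-PJ)\ell_g$. This sequence is bounded in $L^1$, so $PJ\ell_g=\ell_g$. For the strictly convex function $\rho(y)=\sqrt{1+|y|^2}$, Jensen's inequality now gives
\[
\int\rho(\ell_g)=\int\rho(PJ\ell_g)\leq\int\rho(J\ell_g)\leq\int\rho(\ell_g),
\]
and equality in the last step forces $U_s\ell_g=\ell_g$.

Let $\bar h(\cdot,\gamma)$ be the conditional expectation of $h(\cdot,\gamma)$ with respect to the $A$-invariant sets. It is a cocycle because $A$ is normal. Its restriction to the torsion group $A$ is additive, and hence zero, so $\bar h(\cdot,\gamma)$ depends only on $\pi(\gamma)$. Since $\ell_g$ is $A$-invariant, it is the limit of $\bar h(\cdot,g^k)/k$, and so depends only on $\pi(g)$. Therefore $U_\gamma\ell_g=\ell_{\gamma g\gamma^{-1}}=\ell_g$ for all $\gamma$, and ergodicity finishes the proof.
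\end{proof}

This gives control over any path that consists of a bounded number of straight segments.

\begin{lem}\label{lem:paths}
Fix $g_1,\ldots,g_r\in\Gamma$, a nonzero rational character $\chi$ of $Q'$, and $\eta>0$. For integers $k_i$ with $|k_i|\leq N$, put $\gamma_0=1$ and $\gamma_i=g_1^{k_1}\cdots g_i^{k_i}$. Then
\[
|h(x,\gamma_r)-\lambda\pi(\gamma_r)|\leq\eta N
\quad\text{and}\quad
v_\chi(b(x,\gamma_r))\geq\min_{0\leq i\leq r}\chi(\lambda\pi(\gamma_i))-\eta N
\]
with probability tending to $1$ as $N\to\infty$, uniformly in the $k_i$.
\end{lem}

\begin{proof}
For a single element $g$ and $k\geq0$,
\begin{equation}\label{eq:series}
b(x,g^k)=\sum_{j=0}^{k-1}t^{h(x,g^j)}b(x\cdot g^j,g).
\end{equation}
The quantity $-v_\chi(\beta(\gamma'))$ is at most a constant times the word length of $\gamma'$. By integrability, the word length of $\varphi(x\cdot g^j,g)$ is almost surely $o(j)$. With Lemma~\ref{lem:drift}, this shows that the $j$th term of \eqref{eq:series} almost surely has $v_\chi\geq j\chi(\lambda\pi(g))-o(j)$. The same holds for $g^{-1}$, which proves the lemma for $r=1$. The general case follows from \eqref{eq:cocycle}, by applying this case at the points $x\cdot\gamma_{i-1}$, each of which has the same distribution as $x$.
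\end{proof}

Let $\widehat A'_\chi$ be the Hausdorff completion of $A'$ with respect to $v_\chi$. It is a complete separable metric space, and the affine action of $\Gamma'$ extends to it. We say that a measurable map $F\colon X\to\widehat A'_\chi$ is \emph{equivariant} for $\gamma\in\Gamma$ if
\[
F(x)=\varphi(x,\gamma)*F(x\cdot\gamma)
\]
for almost every $x$. The elements $\gamma$ with this property form a subgroup.

\begin{prop}\label{prop:fixed}
Let $\chi$ be a nonzero rational character of $Q'$.
\begin{enumerate}
\item If $M\subset A$ is a submodule and $\lambda^*\chi\notin\Trop(M)$, then there is a measurable map $X\to\widehat A'_\chi$ that is equivariant for $M$.
\item If $\lambda^*\chi\notin\Trop(A)$, then $\chi\notin\Trop(A')$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\psi=\lambda^*\chi$. It is nonzero, so there is $g\in\Gamma$ with $\psi(\pi(g))>0$. By the estimate for \eqref{eq:series}, the limit $F(x)=\lim_k b(x,g^k)$ exists almost surely in $\widehat A'_\chi$. It is equivariant for $g$.

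To prove (1), it suffices to treat an element $s\in M$ of prime power order $p^e$. By (T1), some $f(t)$ supported in $\{\psi>0\}$ acts on $M$ as the identity. If $N$ is a power of $p$, then $f(t^N)\equiv f(t)^N$ modulo $p$, and so $f(t^N)^{p^{e-1}}\equiv f(t)^{Np^{e-1}}$ modulo $p^e$. Write $f^{p^{e-1}}$ modulo $p^e$ as a sum of monomials $t^{m_1}+\cdots+t^{m_l}$, with repetitions allowed. Then $\psi(m_j)>0$, and
\begin{equation}\label{eq:sparse}
s=t^{Nm_1}s+\cdots+t^{Nm_l}s
\end{equation}
for every power $N$ of $p$. Choose $g_j\in\Gamma$ lifting $m_j$. Since $A$ is abelian, \eqref{eq:sparse} says that
\[
sg^N=g^N\gamma_N,\qquad\text{where}\quad\gamma_N=\prod_{j=1}^l g_j^Ng^{-N}s\,g^Ng_j^{-N}.
\]
By \eqref{eq:cocycle},
\[
b(x,sg^N)-b(x,g^N)=t^{h(x,g^N)}b(x\cdot g^N,\gamma_N).
\]
Starting from $g^N$, the corners of the path $\gamma_N$ lie over the points $N\pi(g)$, $N\pi(g)+Nm_j$, and $Nm_j$ of $Q$. At each of them, $\psi$ is a fixed positive multiple of $N$. Hence Lemma~\ref{lem:paths} shows that the displayed difference tends to zero in probability in $\widehat A'_\chi$. Its almost sure limit is $\varphi(x,s)*F(x\cdot s)-F(x)$, which proves (1).

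For (2), take $M=A$. The difference $\Delta$ of two maps that are equivariant for $g$ satisfies $\Delta(x)=t^{h(x,g^k)}\Delta(x\cdot g^k)$. The right side tends to zero in probability, so $F$ is the only such map. The subgroup generated by $A$ and $g$ is normal in $\Gamma$. For any $\gamma\in\Gamma$, the map $x\mapsto\varphi(x,\gamma)*F(x\cdot\gamma)$ is therefore equivariant for this subgroup, and hence equal to $F$. So $F$ is equivariant for all of $\Gamma$.

It follows that $\gamma'x\mapsto\gamma'*F(x)$ is a $\Gamma$-invariant map from $\Omega$ to $\widehat A'_\chi$ that commutes with $\Gamma'$. It pushes the finite measure on $\Omega/\Gamma$ forward to a $\Gamma'$-invariant measure. An element $\gamma'$ with $\chi(\pi'(\gamma'))>0$ acts as a contraction, so this measure is concentrated at one point, which is then fixed by $\Gamma'$. Since $a\in A'$ acts as translation by $\beta(a)$, we conclude that $v_\chi$ is infinite on $\beta(A')$. Thus $\beta(A')$ is contained in $\{v_\chi\geq0\}$, and is finitely generated over the noetherian monoid ring of $\{\chi\geq0\}$. As $\beta(A')$ is the quotient of $A'$ by a finite submodule, the same is true of $A'$.
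\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\geq1$, let $V_d$ be the span of the cones $\Trop(\pp)$ with $\pp\in\Ass A$ and $\dim\pp\geq d$. Define $V'_d$ in the same way, and let $\lambda'$ be the analogue of $\lambda$ with the two groups exchanged. We claim that $\lambda^*$ maps $V'_d$ isomorphically onto $V_d$, and that $\lambda'^*$ maps $V_d$ isomorphically onto $V'_d$.

The claim for $d=1$ implies the theorem. Indeed, rational characters are dense in $\Trop(A')$ and $\Trop(A)$ is closed, so Proposition~\ref{prop:fixed}(2) gives $\lambda^*\Trop(A')\subset\Trop(A)$. The same holds for $\lambda'$, and hence
\[
\lambda^*\lambda'^*\Trop(A)\subset\lambda^*\Trop(A')\subset\Trop(A).
\]
By Lemma~\ref{lem:onto}, both inclusions are equalities.

The claim is trivial for large $d$, and we assume it for $d+1$. It is enough to prove that $V_d\subset\lambda^*V'_d$, because the symmetric inclusion then forces the dimensions to agree. Suppose that this inclusion fails. Then some $w\in Q\otimes\RR$ is annihilated by $\lambda^*V'_d$ but not by $V_d$. Since $V_{d+1}=\lambda^*V'_{d+1}$ annihilates $w$, there is $\pp\in\Ass A$ of dimension exactly $d$ such that $\Trop(\pp)$ does not annihilate $w$. Choose $s\in A$ with annihilator $\pp$.

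We begin by controlling the components of $A'$ of higher dimension. By induction, $\lambda^*$ is injective on $V'_{d+1}$, so the fan
\[
Y=\{\chi\in V'_{d+1}:\lambda^*\chi\in\Trop(\pp)\}
\]
has dimension at most $d$. Apply Lemma~\ref{lem:count} to $A'$, with $Y_\qq=Y$ when $\dim\qq>d$ and with $Y_\qq$ empty otherwise. Let $C_>$, $C_=$, and $C_<$ be the unions of the resulting sets $C_\qq$ over the primes of dimension greater than, equal to, and less than $d$. For each $\chi\in C_>$, Proposition~\ref{prop:fixed}(1) gives a map $F_\chi$ such that, almost surely,
\begin{equation}\label{eq:pinned}
F_\chi(x)=b(x,a)+t^{h(x,a)}F_\chi(x\cdot a)\qquad\text{for all }a\in\ZZ[Q]s.
\end{equation}
Choose a constant $K$ and a set $X_0\subset X$ of measure at least $9/10$ such that $v_\chi(F_\chi)\geq-K$ on $X_0$ for all $\chi\in C_>$, and such that $X_0$ is covered by at most $K$ translates of $X'$ under $\Gamma$. The last condition implies that $\varphi(x,\cdot)$ is at most $K$-to-one on $\{\gamma:x\cdot\gamma\in X_0\}$, because for each $\gamma'$ the $\Gamma$-orbit of $\gamma'^{-1}x$ in $\Omega$ meets $X_0$ in at most $K$ points.

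Next we construct a long box. Fix a basis of $Q$, and let $0<\varepsilon<1$. Arbitrarily large multiples of $w$ lie arbitrarily close to $Q$, and $C_=$ is contained in $V'_d$. So there is $u\in Q$, not annihilated by $\Trop(\pp)$, such that $|\chi(\lambda u)|\leq\varepsilon$ for all $\chi\in C_=$. Some valuation is nonzero on $t^u$, so $t^u$ is transcendental over the prime field in $\ZZ[Q]/\pp$. Extend it to a transcendence basis $t^u,t^{e_2},\ldots,t^{e_d}$, with the $e_i$ taken from the fixed basis of $Q$. For a large integer $L$, put
\[
B=\{k_1u+k_2e_2+\cdots+k_de_d:\ k_i\in\ZZ,\ 0\leq k_1\leq L/\varepsilon,\ 0\leq k_2,\ldots,k_d\leq L\}.
\]
Then $|B|\geq L^d/\varepsilon$, and the elements $t^qs$ for $q\in B$ are linearly independent over the prime field. Their subset sums are the vertices of a hypercube $H\subset A$ of dimension $|B|$, whose edges go from $a$ to $a+t^qs$ when $q$ does not occur in $a$.

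Write $t^qs$ as the conjugate of $s$ by a product of powers of fixed lifts of $u,e_2,\ldots,e_d$, and apply Lemma~\ref{lem:paths}. As $L\to\infty$ with $\varepsilon$ fixed, $h(x,t^qs)/L$ tends to zero in probability, and with probability tending to 1 we have
\begin{equation}\label{eq:edge}
v_\chi(b(x,t^qs))\geq
\begin{cases}
-c_1L&\text{for }\chi\in C_=,\\
-c_1(\varepsilon)L&\text{for }\chi\in C_<.
\end{cases}
\end{equation}
Both statements are uniform in $q\in B$. The constant $c_1$ is independent of $\varepsilon$, by the choice of $u$.

Choose $x$ at random, and independently choose a uniformly random translate of the tiling of $Q'\otimes\RR$ by cubes of side $L$. Call an edge from $a$ to $a'=a+t^qs$ \emph{good} if $x\cdot a$ and $x\cdot a'$ lie in $X_0$, if \eqref{eq:edge} holds at the point $x\cdot a$, and if $h(x,a)$ and $h(x,a')$ lie in the same cube. By invariance of the measure, each edge is good with probability at least $4/5-o(1)$. For large $L$, we can therefore fix a tiling and a point $x$ satisfying \eqref{eq:pinned} for which at least half of the edges are good. A subgraph of a hypercube with $k$ vertices has at most $\frac12k\log_2k$ edges \cite{Harper}. Hence the graph of good edges has a connected component $H_0$ with at least $2^{|B|/2}$ vertices.

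All of the values $h(x,a)$ for $a\in H_0$ lie in a single cube. So $h(x,\cdot)$ takes a constant value $z$ on a subset $H_1\subset H_0$ with
\begin{equation}\label{eq:lower}
\log|H_1|\geq\frac{\log2}{2\varepsilon}L^d-O(\log L).
\end{equation}
Fix $a_0\in H_1$, and consider the elements
\[
m(a)=t^{-z}\bigl(b(x,a)-b(x,a_0)\bigr)\in A',\qquad a\in H_1.
\]
By \eqref{eq:pinned}, we have $v_\chi(m(a))\geq-K$ for $\chi\in C_>$. Joining $a_0$ to $a$ by good edges and using \eqref{eq:cocycle} expresses $m(a)$ as a sum of elements that satisfy \eqref{eq:edge}, each multiplied by some $\pm t^y$ with $|y|$ at most the diameter of the cube. It follows that $v_\chi(m(a))\geq-c_2L$ for $\chi\in C_=$, and $v_\chi(m(a))\geq-c_2(\varepsilon)L$ for $\chi\in C_<$, where $c_2$ is independent of $\varepsilon$. The map $a\mapsto m(a)$ has fibers of bounded size, because the same is true of $\varphi(x,\cdot)$ on $H_1$ and of $(\beta,\pi')$. Lemma~\ref{lem:count} now gives
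\[
\log|H_1|\leq c_3L^d+c_3(\varepsilon)L^{d-1},
\]
with $c_3$ independent of $\varepsilon$. Taking $\varepsilon$ small and then $L$ large contradicts \eqref{eq:lower}. This proves the claim, and with it the theorem.
\end{proof}

\begin{rem}
It is essential that the number of terms in \eqref{eq:sparse} does not depend on $N$. Lemma~\ref{lem:paths} gives no rate of convergence, so it controls only a bounded number of paths at a time. In characteristic zero, the relations obtained by taking powers of $f$ need not have bounded length. Example~\ref{ex:sharp} shows that an extension to that case would have to use more than integrability.
\end{rem}

\begin{question}
Do any two quasi-isometric finitely generated metabelian groups have linearly isomorphic Bieri--Strebel cones?
\end{question}

\noindent In the torsion case, each facet of $\Trop(\pp)$ has a natural weight: its tropical multiplicity, times the length of the $\pp$-power torsion of $A_\pp$, times the logarithm of the characteristic.

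\begin{question}
Does $\lambda^*$ identify the resulting tropical cycles in each dimension?
\end{question}

\end{document}
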